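\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{remq}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Ci}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\rv}{\mathsf{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Att}{\mathrm{Att}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\IC}{\mathrm{IC}}
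\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\title{Stable envelopes and Okounkov's conjecture for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach Nakajima varieties to a smooth projective curve of genus $g\geq 2$ by framing semistable Higgs bundles at a point, and we construct their stable envelopes. They give a solution of the quantum Yang--Baxter equation on the cohomology of moduli spaces of parabolic Higgs bundles. We prove the analogue of Okounkov's conjecture for this solution: the root spaces of its Lie superalgebra are the cohomology groups of Hitchin moduli spaces, so their characters are given by Schiffmann's Kac polynomials. As an application, we show that the positive half of this Lie superalgebra is freely generated by intersection cohomology, and hence is isomorphic to the BPS Lie algebra of the curve.
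\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $Q$ be a quiver. A splitting of the framing space defines a torus action on the Nakajima varieties of $Q$ whose fixed components are products of smaller Nakajima varieties. Maulik and Okounkov \cite{MO} showed that the stable envelopes of this action produce a solution of the Yang--Baxter equation
\begin{equation}\label{YBE}
R_{12}(u)R_{13}(u+u')R_{23}(u')=R_{23}(u')R_{13}(u+u')R_{12}(u),
\end{equation}
and from it a Lie algebra $\g_Q$ and a Yangian. The envelopes were lifted to elliptic cohomology in \cite{AO}. Botta \cite{B1} expressed them as shuffle products of the envelopes of the factors and suggested a link with cohomological Hall algebras, which he developed in \cite{B2}. Through such a link, Botta--Davison \cite{BD} and Schiffmann--Vasserot \cite{SV} proved \emph{Okounkov's conjecture}: the graded characters of the root spaces of $\g_Q$ are the Kac polynomials, which count absolutely indecomposable representations of $Q$ over finite fields. Stable envelopes have since been extended to quivers with potential \cite{COZZ}.

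Curves have Kac polynomials too. Schiffmann \cite{S1} proved that the number of absolutely indecomposable vector bundles of given rank $v$ and degree on a genus $g$ curve over a finite field is a polynomial $A_{g,v}$ in the $2g$ Frobenius eigenvalues. By \cite{Me} it does not depend on the degree. In \cite{S2} Schiffmann proposed that the Lie theory of quivers should have a counterpart for curves. The Hall algebra side of this counterpart now exists \cite{SS,Mi,KK,DHS1,DHS2,DHKSV}. To our knowledge, the $R$-matrix side has been missing. The closest constructions we know concern sheaves of rank zero: Minets's analogues of Nakajima varieties \cite{Mi} and Arbesfeld's $R$-matrix for Hilbert schemes of points on a surface \cite{Ar}. In this article we construct the $R$-matrix of a curve and prove Okounkov's conjecture for it.

Fix a smooth connected projective complex curve $C$ of genus $g\geq2$ with canonical bundle $K$, a point $p\in C$ and a slope $\mu\in\Q$. The variety $M(v,w)$ parametrizes a semistable pair $(E,\phi:E\to E\otimes K(p))$ of rank $v$ and slope $\mu$, together with maps
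\[
i:\Ci^w\to E_p,\qquad j:E_p\to\Ci^w,\qquad \Res_p\phi+ij=0,
\]
such that $i$ generates the pair. It is smooth and symplectic. A torus $\Ci^\times_\hbar$ scales $\phi$ and $j$, and we set
\[
V=\bigoplus_v H^{*+\dim M(v,1)}_{\Ci^\times_\hbar}(M(v,1)).
\]

\begin{thm*}[\ref{thm YBE}]
The stable envelopes of $M(v,2)$ define an operator $R(u)$ on $V\otimes V$, rational in $u$ and $\hbar$, that satisfies \eqref{YBE} and has an expansion $R(u)=1+\hbar\,\rr/u+O(u^{-2})$.
\end{thm*}

The matrix coefficients of $\rr$ span a Lie superalgebra $\g=\bigoplus_v\g_v$ over $\Q[\hbar]$. Let $\Hit_v$ be the moduli space of stable Higgs bundles of rank $v$ and degree one on $C$.

\begin{thm*}[\ref{thm main}]
For every $v>0$ with $\mu v\in\Z$, the root space $\g_v$ is free over $\Q[\hbar]$ and
\[
\g_v/\hbar\g_v\cong H^{*+\dim\Hit_v}(\Hit_v)
\]
as graded Hodge structures. In particular
\[
\sum_m(-1)^m\dim(\g_v/\hbar\g_v)^m\,t^{-m}=A_{g,v}(t,\dots,t).
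\]
\end{thm*}

In Theorem \ref{thm free} we also determine the bracket on $\n=\bigoplus_{v>0}\g_v$. It is the free Lie superalgebra on the intersection cohomology of the moduli spaces of semistable Higgs bundles of slope $\mu$.

Unlike the proofs for quivers in \cite{BD,SV}, ours does not use an action of a Hall algebra. It rests on the following observation. The decomposition theorem singles out a summand $P_w$ of the cohomology of $M(v,w)$, supported where the framing data vanish. A class in $P_w$ has the same expansion in the stable envelopes of all chambers, so this expansion is a symmetric tensor killed by $\rr$. These equations, which resemble Kostant's quadratic equations for a Cartan component, force the tensor to be obtained from the vacuum by applying $\n$. It follows that $P_w$ converges to $U(\n)$ as $w\to\infty$. The same limit is computed by the integrality theorem of Kinjo and Koseki \cite{KK}.

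Our results concern one slope at a time and singular cohomology. We do not compare the whole Yangian of $R(u)$ with the Hall algebra.

\subsection{Organization of the paper}

Section \ref{S2} introduces the varieties $M(v,w)$. In Section \ref{S3} we construct their stable envelopes and prove an associativity property, and in Section \ref{S4} we define $R(u)$ and $\g$. These two sections follow the method of \cite[Chapters 3--5]{MO}. A proper map to an affine variety, which is assumed there, is not available to us for $w\geq2$, so we include the proofs. Section \ref{S5} identifies $P_w$ with $U(\n)$, and Section \ref{S6} deduces the main theorem. Section \ref{S7} contains the applications. A dimension estimate is proved in the appendix.

\section{Definitions and notation}\label{S2}

Cohomology has rational coefficients. Tensor products, brackets and symmetric algebras follow the Koszul sign rule for the cohomological degree. The cohomology of a smooth variety of even dimension $d$ is always shifted by $[d]$ and Tate twisted by $(d/2)$. Ranks are nonnegative integers $v$ with $\mu v\in\Z$.

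\subsection{Higgs pairs}

By a \emph{pair} we mean a semistable pair $(E,\phi:E\to E\otimes K(p))$ of slope $\mu$, or zero. Pairs form an abelian category on which $E\mapsto E_p$ is exact. Its subobjects, called \emph{subpairs}, are the $\phi$-invariant subbundles of slope $\mu$ and zero. By the residue theorem, $\Res\phi\in\End(E_p)$ has trace zero.

We use the following standard facts \cite{Ni,Si}. The stack of pairs of rank $v$ is $[Y_v/G]$, where $G$ is a general linear group and $Y_v$ has a quasi-projective good quotient $Y_v\to N_v$. The Hitchin map of $N_v$ is proper. Subpairs are parametrized by a closed subscheme of a relative Quot scheme, which is projective over $Y_v$. The direct sum map $N_{v'}\times N_{v''}\to N_{v'+v''}$ is finite: it is proper by compatibility with the Hitchin maps, and quasi-finite by the Jordan--H\"older theorem.

The equation $\Res\phi=0$ defines the stack $\mathfrak H_v$ of semistable Higgs bundles, with moduli space $q:\mathfrak H_v\to B_v$. For $v>0$, the variety $B_v$ is irreducible of dimension $2(g-1)v^2+2$, and its stable locus is smooth and dense.

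\subsection{Definition of the Nakajima varieties of a curve}

Let $W=\Ci^w$ with $w\geq1$.

\begin{defn}
A \emph{framed pair} with parameter $\lambda\in\A^1$ is a pair $(E,\phi)$ with linear maps $i:W\to E_p$ and $j:E_p\to W$ such that
\[
\Res\phi+ij=\lambda\cdot\mathrm{id}.
\]
For a subspace $W'\subset W$, let $\langle W'\rangle$ be the smallest subpair whose fiber at $p$ contains $i(W')$. The framed pair is \emph{stable} if $\langle W\rangle=E$.
\end{defn}

The stack of framed pairs of rank $v$ is $[Z/G]$ with $Z$ affine over $Y_v$. Hence $Z$ has a good quotient $\widetilde M_0(v,w)$, which is affine over $N_v$. A tilde will always indicate a family over the $\lambda$-line, and we drop it for the fiber over $\lambda=0$. Setting $i=j=0$ embeds $B_v$ in $M_0(v,w)$ as a closed subvariety.

\begin{propn}\label{moduli}
The following holds.
\begin{enumerate}
\item Stable framed pairs have a fine moduli space $\widetilde M(v,w)$, and the natural map $\pi:\widetilde M(v,w)\to\widetilde M_0(v,w)$ is projective.
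\item $\widetilde M(v,w)$ is smooth over $\A^1$, and $M(v,w)$ is symplectic of dimension $2(g-1)v^2+2vw$.
\item Every framed pair with $\lambda\neq0$ is stable.
\item Inside $M(v,w)$ we have $\pi^{-1}(B_v)=\{j=0\}$ as sets.
\item $M(v,1)$ is projective over the Hitchin base of $N_v$.
\end{enumerate}
\end{propn}

\begin{proof}
(1) A cocharacter of $G$ under which a point of $Z$ has a limit determines a finite decreasing filtration by subpairs $E^{\geq m}$ with
\[
i(W)\subset E_p^{\geq0},\qquad j(E_p^{\geq1})=0.
\]
Every such filtration arises in this way. The limit is the associated graded object, and the weight on $\det E_p$ is $\sum_m m\rk(\mathrm{gr}^mE)$. For a stable framed pair we have $E^{\geq0}=E$, so this weight is positive for every nontrivial filtration. For an unstable one, the filtration with $\mathrm{gr}^0=\langle W\rangle$ and $\mathrm{gr}^{-1}=E/\langle W\rangle$ has negative weight.

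We apply the Hilbert--Mumford criterion to the total space of $\det E_p$, locally on $\widetilde M_0(v,w)$, as in \cite{Ki}. It shows that the stable framed pairs form a GIT semistable locus, so their quotient is projective over $\widetilde M_0(v,w)$. If $f$ is an automorphism of a stable framed pair, then $\ker(f-1)$ contains $\langle W\rangle$, so $f=1$. Thus $G$ acts freely on this locus, and the moduli space is fine.

(2) Consider the stack of vector bundles with a trivialization of the fiber at $p$. Its cotangent space at $E$ is $H^1(\End E(-p))^*=H^0(\End E\otimes K(p))$, and the moment map for changing the trivialization is the residue \cite{Ma}. Therefore framed pairs with $\lambda=0$ form an open substack of the cotangent stack of the smooth stack $\mathfrak B$ of couples $(E,i)$, which has dimension $(g-1)v^2+vw$.

Write $\mathfrak B$ locally as $[U/(G'\times \mathrm{GL}_v)]$, where $U$ is a smooth variety and $\mathrm{GL}_v$ changes the trivialization. Let $\mathsf m$ be the moment map of $T^*U$. Framed pairs with parameter $\lambda$ are then described by $\mathsf m=(0,\lambda\cdot\mathrm{id})$. The map $\mathsf m$ is a submersion at points with trivial stabilizer, so the claim follows by symplectic reduction.

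(3) The residue of the pair $E/\langle W\rangle$ is $\lambda\cdot\mathrm{id}$ and has trace zero.

(4) A point maps to $B_v$ exactly when it has a filtration as in (1) with $i(W)\subset E_p^{\geq1}$ and $j(E_p^{\geq0})=0$. For a stable point this forces $E^{\geq1}=E$, and hence $j=0$. Conversely, if $j=0$ we take $E=\mathrm{gr}^1E$.

(5) For $w=1$, the invariants of the center of $G$ are generated over $\mathcal O_{Y_v}$ by the entries of $ij=-\Res\phi$. So $M_0(v,1)\to N_v$ is a closed embedding.
\end{proof}

\begin{eg}
For $v>0$, a point of $M(v,1)$ is a pair with a generating line $\ell=\mathrm{im}(i)\subset E_p$ such that $\mathrm{im}(\Res\phi)\subset\ell\subset\ker(\Res\phi)$. So $M(v,1)$ is a moduli space of parabolic Higgs bundles. If $\mu\in\Z$, then $M(1,w)=T^*\mathrm{Pic}^\mu(C)\times T^*\mathbb P^{w-1}$.
\end{eg}

\subsection{Group actions and torus-fixed points}

An element $h\in\mathrm{GL}(W)$ acts by $(i,j)\mapsto(ih^{-1},hj)$. This action preserves the symplectic form and factors through $\mathrm{PGL}(W)$. The torus $\Ci^\times_\hbar$ scales $\phi$, $j$ and $\lambda$ with weight $\hbar$. Let $T_w$ be the product of $\Ci^\times_\hbar$ and the diagonal torus of $\mathrm{PGL}(W)$. We put
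\[
\kk=\Q[\hbar],\qquad \kk_w=H_{T_w}(\mathrm{pt})=\kk[a_s-a_t],\qquad \mathsf H_w=\bigoplus_vH_{T_w}(M(v,w)).
\]

Let $W=W'\oplus W''$ be a splitting into nonzero coordinate subspaces of dimensions $w'$ and $w''$. Let $\sigma$ be the cocharacter with weight one on $W'$ and weight zero on $W''$. We abbreviate $X=M(v,w)$ and $X_0=M_0(v,w)$. At a $\sigma$-fixed point the action lifts to a grading of the pair, and by stability only the weights $0$ and $1$ occur. Thus
\[
X^\sigma=\bigsqcup_k F_k,\qquad F_k=M(v',w')\times M(v'',w''),\qquad v'=k,\quad v''=v-k,
\]
and likewise over $\A^1$. The normal bundle of $F_k$ is $N_+\oplus N_-$, where $\sigma$ has weight $\pm1$ on $N_\pm$. The symplectic form gives $N_+\cong\hbar\otimes N_-^\vee$, so both bundles have rank
\begin{equation}\label{nk}
n_k=w'v''+w''v'+(2g-2)v'v''.
\end{equation}
Choose $u=a_s-a_t$, where $s$ indexes a coordinate of $W'$ and $t$ a coordinate of $W''$. Then $H_{T_w}(X^\sigma)=H_{T_w/\sigma}(X^\sigma)[u]$.

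\subsection{Attracting sets}

Call a subpair $E'$ of a framed pair \emph{compatible} if $i(W')\subset E'_p$ and $j(E'_p)\subset W'$. In this case $(E',W')$ and $(E/E',W'')$ are framed pairs with the same parameter $\lambda$. By the Rees construction, $\lim_{t\to0}\sigma(t)x$ exists and lies in $\widetilde F_k$ if and only if $\langle W'\rangle$ is compatible and has rank $k$. The limit is then the direct sum of the subobject and the quotient. Such points form an affine bundle $\Att(\widetilde F_k)\to\widetilde F_k$ of rank $n_k$.

\begin{lma}\label{closed}
The set $\widetilde X_{\leq k}=\bigcup_{l\leq k}\Att(\widetilde F_l)$ is closed. Over $\lambda\neq0$, each $\Att(\widetilde F_k)$ is closed.
\end{lma}

\begin{proof}
The existence of a compatible subpair of a given rank is a closed condition, because subpairs are parametrized by a projective scheme. If $E'$ is compatible, so is $\langle W'\rangle\subset E'$. This gives the first claim. For $\lambda\ne0$, Proposition \ref{moduli}(3) gives $\langle W'\rangle=E'$, and the second claim follows.
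\end{proof}

For any cocharacter $\tau$ of $\mathrm{GL}(W)$, the points of $\widetilde X_0$ that have a limit under $\tau$ form a closed subset, on which $\lim_\tau$ is a morphism. Indeed, $\widetilde X_0$ is affine over $N_v$, where $\tau$ acts trivially. Since $\pi$ is proper, $x\in\widetilde X$ has a limit if and only if $\pi(x)$ does.

\subsection{Topology}

\begin{propn}\label{isotropy}
If $F$ and $F'$ are smooth closed equidimensional symplectic subvarieties of $X$, then
\[
\dim(F'\times_{X_0}F)\leq\tfrac12(\dim F+\dim F').
\]
\end{propn}

The proof is in the appendix. For any cocharacter $\tau$ of $\mathrm{GL}(W)$, the components of $X^\tau$ are symplectic, and their attracting sets are affine bundles of rank half the codimension. Hence
\begin{equation}\label{attr bound}
\dim\{(x,y)\in X\times F:\ \textstyle\lim_\tau\pi(x)=\pi(y)\}\leq\tfrac12(\dim X+\dim F).
\end{equation}

The proposition also says that $\pi|_F$ is semismall. By the decomposition theorem,
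\[
\cG_F=\pi_*\Q_F[\dim F]
\]
is a semisimple perverse sheaf. A \emph{Lagrangian correspondence} from $F$ to $F'$ will mean a rational cycle of dimension $\frac12(\dim F+\dim F')$ on $F'\times_{X_0}F$. It acts on equivariant cohomology through a morphism of perverse sheaves $\cG_F\to\cG_{F'}$ \cite[Sections 8.6 and 8.9]{CG}.

By Proposition \ref{moduli}(5), $M(v,1)$ is projective over an affine space that $\Ci^\times_\hbar$ contracts to a point. So its cohomology is pure and its equivariant cohomology is free. Thus $V=\mathsf H_1=\bigoplus_vV(v)$ is a sum of free $\kk$-modules of finite rank. We write $\vac$ for the unit in $V(0)=\kk$, $\vac^*$ for the dual functional, and $\rv$ for the operator that acts by $v$ on $V(v)$. Tensor products are taken over $\kk$.

\section{Stable envelopes}\label{S3}

\subsection{Construction}

Let $\widetilde\Gamma_k\subset\widetilde X\times_{\A^1}\widetilde F_k$ be the closure of the graph of $\Att(\widetilde F_k)\to\widetilde F_k$. Its points $(x,y)$ satisfy $\lim_\sigma\pi(x)=\pi(y)$, so it is proper over $\widetilde X$. Let $\Gamma_k$ be the specialization of this cycle to $\lambda=0$.

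\begin{defn}
The \emph{stable envelope} $\Stab_{W',W''}:H_{T_w}(X^\sigma)\to H_{T_w}(X)$ is given on $F_k$ by the correspondence $(-1)^{w'v''}\Gamma_k$.
\end{defn}

\begin{propn}\label{stab}
The map $\Stab_{W',W''}$ sends $H_{T_w}(F_k)$ to classes supported on $X_{\leq k}$. Let $S_{lk}:H_{T_w}(F_k)\to H_{T_w}(F_l)$ be its composition with restriction to $F_l$. Then
\[
S_{kk}=(-1)^{w'v''}e(N_-),\qquad S_{lk}=\hbar\,u^{n_l-1}\rho_{lk}+O(u^{n_l-2})\quad(l\neq k),
\]
where $\rho_{lk}$ is a Lagrangian correspondence.
\end{propn}

\begin{proof}
By Lemma \ref{closed}, $\widetilde\Gamma_k$ lies over $\widetilde X_{\leq k}$, and away from $\bigcup_{l<k}\widetilde X_{\leq l}$ it equals the graph. This gives the support and $S_{kk}$.

Let $l\neq k$, and let $\gamma$ be the equivariant refined Gysin pullback of $[\widetilde\Gamma_k]$ to $\widetilde F_l\times_{\A^1}\widetilde F_k$. By the second part of Lemma \ref{closed}, the intersection lies over $\lambda=0$. So $\gamma$ is an equivariant Chow class on $F_l\times_{X_0}F_k$. Its dimension is $D-n_l+1$, where $D=\frac12(\dim F_l+\dim F_k)$.

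Gysin maps commute, so $S_{lk}$ is given, up to its sign, by the Gysin restriction of $\gamma$ to $\lambda=0$. As $\lambda$ vanishes on the support of $\gamma$, this restriction is $\hbar\gamma$. Write $\gamma=\sum_m\gamma_mu^m$, where $\gamma_m$ is $T_w/\sigma$-equivariant of dimension $D-n_l+1+m$. By Proposition \ref{isotropy}, $\gamma_m=0$ for $m\geq n_l$, and $\gamma_{n_l-1}$ is a Lagrangian correspondence.
\end{proof}

The next lemma shows that the axioms of \cite[Theorem 3.3.4]{MO} characterize this map.

\begin{lma}\label{unique}
Let $\alpha\in H_{T_w}(X)$ be supported on $X_{\leq v}$. If $\deg_u\alpha|_{F_k}<n_k$ for all $k$, then $\alpha=0$.
\end{lma}

\begin{proof}
Suppose that $\alpha$ is the pushforward of a Borel--Moore class $\beta$ on $X_{\leq k}$. On the open subset $\Att(F_k)$, the class $\beta$ is the pullback of some $\beta'\in H_{T_w}(F_k)$, and $\alpha|_{F_k}=e(N_-)\beta'$. The leading term of $e(N_-)$ is $(-u)^{n_k}$, so $\beta'=0$. Hence $\beta$ comes from $\bigcup_{l<k}X_{\leq l}$, and we conclude by descending induction.
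\end{proof}

The matrix $(S_{lk})$ is triangular. So, by the localization theorem, $\Stab_{W',W''}$ is an isomorphism over the fraction field of $\kk_w$.

\subsection{Products of stable envelopes}

The following statement plays the role that the triangle lemma of \cite{MO} and the shuffle formula of \cite{B1} play for quivers.

\begin{propn}\label{assoc}
If $W=W_1\oplus W_2\oplus W_3$, then
\[
\Stab_{W_1\oplus W_2,W_3}\circ(\Stab_{W_1,W_2}\times\mathrm{id})=\Stab_{W_1,W_2\oplus W_3}\circ(\mathrm{id}\times\Stab_{W_2,W_3}).
\]
\end{propn}

\begin{proof}
Let $F=\prod_sM(v_s,w_s)$. On $F$ both sides carry the sign $(-1)^{w_1v_2+w_1v_3+w_2v_3}$. Composition of correspondences over $\A^1$ commutes with specialization. So, without the sign, both sides are specializations of equivariant Chow classes of dimension $\frac12(\dim X+\dim F)+1$, defined on closed subsets of $\widetilde X\times_{\A^1}\widetilde F$ that are proper over $\widetilde X$.

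On each of the two supports, $\pi(y)$ is an iterated limit of $\pi(x)$, first under a cocharacter $\sigma_1$ and then under a cocharacter $\sigma_2$. Since $\widetilde X_0$ is affine over $N_v$, this is the limit under $\sigma_1^N\sigma_2$ for a fixed $N\gg0$. By \eqref{attr bound}, the central fibers of the supports have dimension at most $\frac12(\dim X+\dim F)$. It therefore suffices to compare the two classes over $\lambda\neq0$.

There the correspondences are graphs of smooth maps defined on closed subvarieties. Both composites are the graph of the map that takes the graded object of $\langle W_1\rangle\subset\langle W_1\oplus W_2\rangle\subset E$, defined on the locus where these two subpairs are compatible with $W_1$ and $W_1\oplus W_2$ respectively.
\end{proof}

Consequently every ordering of the coordinates of $W$ gives a well-defined map $V^{\otimes w}\otimes\kk_w\to\mathsf H_w$. It is an isomorphism over the fraction field, and it is injective because its source is free. We write $\Stab_W$ for the map attached to the standard ordering.

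\begin{remq}
The variety $M(v,w)$ is smooth and quasi-projective, it has a polarization coming from $\mathfrak B$, and the union of its attracting sets is closed. These are the hypotheses under which \cite[Theorem 1]{Ok} provides elliptic stable envelopes. We will not use them.
\end{remq}

\section{The $R$-matrix of a curve}\label{S4}

\subsection{The Yang--Baxter equation}

Over the fraction field of $\kk_w$, define an operator on the cohomology of $X^\sigma$ by
\[
R_{W',W''}=\Stab_{W'',W'}^{-1}\circ\Stab_{W',W''}.
\]

\begin{lma}\label{expansion}
We have $R_{W',W''}=1+\hbar\,\rr_{W',W''}/u+O(u^{-2})$, where $\rr_{W',W''}$ is a sum of Lagrangian correspondences between the $F_k$. Its diagonal block at $F_k$ is the scalar $-n_k$.
\end{lma}

\begin{proof}
By Proposition \ref{stab}, each of the two restriction matrices is its diagonal part multiplied by $1+\hbar\rho/u+O(u^{-2})$, with $\rho$ Lagrangian and off-diagonal. Let $x_m-u$ be the Chern roots of $N_-$. Since $n_k\equiv w'v''+w''v'\pmod 2$, the ratio of the diagonal parts is
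\begin{equation}\label{ratio}
\frac{(-1)^{w'v''}e(N_-)}{(-1)^{w''v'}e(N_+)}=\prod_{m=1}^{n_k}\frac{u-x_m}{u-x_m+\hbar}=1-\frac{n_k\hbar}{u}+O(u^{-2}).
\end{equation}
The lemma follows.
\end{proof}

For $w'=w''=1$ we obtain operators $R(u)$ and $\rr$ on $V\otimes V$. The transposition in $\mathrm{GL}_2$ interchanges the two envelopes. Hence $R_{21}(-u)R_{12}(u)=1$ and $\rr_{21}=\rr_{12}$.

\begin{thm}\label{thm YBE}
The operator $R(u)=1+\hbar\,\rr/u+O(u^{-2})$ satisfies the Yang--Baxter equation \eqref{YBE}.
\end{thm}

\begin{proof}
By Proposition \ref{assoc}, the envelopes of two orderings that differ by an adjacent transposition are related by
\begin{equation}\label{adjacent}
\Stab_{\dots,s,t,\dots}=\Stab_{\dots,t,s,\dots}\circ R_{st}(a_s-a_t).
\end{equation}
For $w=3$, both sides of \eqref{YBE} therefore equal $\Stab_{3,2,1}^{-1}\circ\Stab_{1,2,3}$.
\end{proof}

Let $W_0$ be one more coordinate line. By \eqref{adjacent}, the map $1\otimes\Stab_W$ intertwines $R_{0w}\cdots R_{01}$ with $R_{W_0,W}$. Taking coefficients of $u^{-1}$ gives, over the fraction field of $\kk_w$,
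\begin{equation}\label{r additive}
\rr_{W_0,W}\circ(1\otimes\Stab_W)=(1\otimes\Stab_W)\circ\sum_{s=1}^w\rr_{0s}.
\end{equation}

\begin{eg}
Let $\mu\in\Z$. On $V(1)\otimes\vac\oplus\vac\otimes V(1)$, the restriction matrices of $\Stab_{1,2}$ and $\Stab_{2,1}$ are those of $T^*\mathbb P^1$:
\[
\begin{pmatrix}\hbar-u&0\\ \hbar&u\end{pmatrix},\qquad\begin{pmatrix}-u&\hbar\\0&\hbar+u\end{pmatrix}.
\]
So this block of $R(u)$ is Yang's matrix $(u+\hbar\,\mathrm{flip})/(u+\hbar)$.
\end{eg}

\subsection{The Lie superalgebra}

For $\xi\in V$ and $\eta\in\bigoplus_v\Hom_\kk(V(v),\kk)$, define an operator on $V$ by
\[
\rr(\eta,\xi)\,y=(\eta\otimes1)\,\rr\,(\xi\otimes y),
\]
and put $\mathsf e(\xi)=\rr(\vac^*,\xi)$. By Lemma \ref{expansion} and \eqref{nk}, if $\xi$ and $\eta$ have the same rank $v$, then
\begin{equation}\label{cartan}
\rr(\eta,\xi)=-\eta(\xi)\big(v+\rv+(2g-2)v\,\rv\big).
\end{equation}
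In particular $\mathsf e(\vac)=-\rv$.

\begin{defn}
Let $\g\subset\End_\kk(V)$ be the $\kk$-span of the operators $\rr(\eta,\xi)$. Let $\g_v$ be the part that changes the rank by $v$, and let $\n=\bigoplus_{v>0}\g_v$.
\end{defn}

By \eqref{cartan}, $\g_0$ is spanned by $1$ and $\rv$.

\begin{lma}\label{lie}
The following holds.
\begin{enumerate}
\item $\g$ is a Lie superalgebra, and $[x\otimes1+1\otimes x,\rr]=0$ for all $x\in\g$.
\item For $v>0$, $x\in\g_v$ and $f\in\g_{-v}$, we have $vx=\mathsf e(x\,\vac)$ and $vf=\rr(\vac^*\circ f,\vac)$.
\item For $v>0$, the Lagrangian correspondence $\Pi_v:\xi\mapsto v^{-1}\mathsf e(\xi)\vac$ is an idempotent on $V(v)$. The map $x\mapsto x\,\vac$ identifies $\g_v$ with its image, and $\g_{-v}$ is the dual module.
\end{enumerate}
\end{lma}

\begin{proof}
The terms of total degree $-2$ in $u,u'$ of \eqref{YBE} give
\[
u'[\rr_{12},\rr_{13}]+(u+u')[\rr_{12},\rr_{23}]+u[\rr_{13},\rr_{23}]=0.
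\]
Hence $[\rr_{12}+\rr_{13},\rr_{23}]=0$. Taking a matrix coefficient in the first factor gives the invariance of $\rr$. Taking matrix coefficients of $[\rr_{13},\rr_{23}]=[\rr_{23},\rr_{12}]$ in the first two factors gives $[\g,\g]\subset\g$.

For (2), evaluate the invariance relation on $\vac\otimes y$, apply $\vac^*\otimes1$, and use $\mathsf e(\vac)=-\rv$. Part (3) follows from (2), together with the identity $\vac^*\circ\rr(\eta,\vac)=v\,\eta\circ\Pi_v$, which comes from $\rr_{21}=\rr_{12}$.
\end{proof}

In particular $\g_v$ is a free graded $\kk$-module of finite rank, and $\bar\g_v=\g_v/\hbar\g_v$ is a graded Hodge substructure of $H^*(M(v,1))$.

\section{Main technical result}\label{S5}

\subsection{The unframed summand}

Let $\cP_w(v)$ be the sum of the simple summands of $\cG_{M(v,w)}$ that are supported on $B_v$, and put
\[
P_w(v)=H_{\Ci^\times_\hbar}(B_v,\cP_w(v)),\qquad P_w=\bigoplus_vP_w(v).
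\]
For the use of such summands in the quiver case, see \cite{Na,DHS2}.

The connected group $\mathrm{PGL}(W)$ acts trivially on $B_v$. So equivariant perverse sheaves on $B_v$, and the morphisms between them, are pulled back from $\Ci^\times_\hbar$-equivariant ones. We obtain a canonical inclusion
\[
P_w\subset P_w\otimes\kk_w\subset\mathsf H_w,
\]
and the classes in $P_w$ are invariant under permutations of the coordinates of $W$.

\begin{propn}\label{main prop}
There is an injective graded $\kk$-linear map $\Delta:P_w\to V^{\otimes w}$ with $\Stab_W(\Delta x)=x$. For $w\geq2v$, the map
\[
U(\n)_v\longrightarrow V^{\otimes w},\qquad z\mapsto z\cdot\vac^{\otimes w}
\]
is an isomorphism onto $\Delta P_w(v)$.
\end{propn}

Here $U(\n)$ is the enveloping algebra over $\kk$, and $\n$ acts diagonally. The proof occupies the rest of this section.

\subsection{Independence of the chamber}

\begin{lma}\label{summand}
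The sum of the simple summands of $\cG_{F_k}$ supported on $B_v$ is the pushforward of $\cP_{w'}(v')\boxtimes\cP_{w''}(v'')$ under the direct sum map.
\end{lma}

\begin{proof}
The map $M_0(v',w')\times M_0(v'',w'')\to X_0$ is affine, since both sides are affine over $N_v$. On the image of $F_k$ it is also proper, and hence finite. A finite map sends a simple summand of $\cG_{M(v',w')}\boxtimes\cG_{M(v'',w'')}$ with support $S$ to a sum of simple perverse sheaves whose support is the image of $S$. By Proposition \ref{moduli}(4), a point of $F_k$ lies over $B_v$ if and only if its two components lie over $B_{v'}$ and $B_{v''}$.
\end{proof}

\begin{lma}\label{both}
For $x\in P_w(v)$ there is a class $y\in\bigoplus_kH_{\Ci^\times_\hbar}(\cP_{w'}(k)\boxtimes\cP_{w''}(v-k))$ such that
\[
x=\Stab_{W',W''}(y)=\Stab_{W'',W'}(y).
\]
The map $x\mapsto y$ is induced by morphisms of perverse sheaves.
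\end{lma}

\begin{proof}
Restriction to $F_k$ is induced by an equivariant morphism $\cG_X\to\cG_{F_k}[2n_k]$. Both $\cP_w(v)$ and $\cG_{F_k}$ are supported where $\sigma$ acts trivially. So the restriction of this morphism to $\cP_w(v)$ belongs to
\[
\bigoplus_{m\geq0}\Hom_{T_w/\sigma}\big(\cP_w(v),\cG_{F_k}[2n_k-2m]\big)\,u^m.
\]
Perverse sheaves have no negative extensions. Hence
\[
x|_{F_k}=u^{n_k}\delta_k(x)+O(u^{n_k-1})
\]
for a morphism of perverse sheaves $\delta_k:\cP_w(v)\to\cG_{F_k}$. Its image lies in the summand of Lemma \ref{summand}. Put $y=\sum_k(-1)^{w''k}\delta_k(x)$.

The diagonal entries at $F_k$ of both envelopes have the leading term $(-1)^{w''k}u^{n_k}$. So, by Proposition \ref{stab}, both $x-\Stab_{W',W''}(y)$ and $x-\Stab_{W'',W'}(y)$ have degree less than $n_k$ on every $F_k$. The class $x$ is supported on $\pi^{-1}(B_v)$, whose points have limits under both $\sigma$ and $\sigma^{-1}$. By Lemma \ref{unique}, both differences vanish.
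\end{proof}

Let $K_w\subset V^{\otimes w}$ be the module of symmetric tensors that are killed by $\rr_{st}$ for all $s\neq t$. Let $K_w(v)$ be its part of total rank $v$.

\begin{lma}\label{Delta}
Every $x\in P_w$ equals $\Stab_W(\Delta x)$ for a unique $\Delta x\in P_1^{\otimes w}$, and $\Delta x\in K_w$. In particular each $P_w(v)$ is free over $\kk$.
\end{lma}

\begin{proof}
The module $P_1$ is a summand of $V$, so it is free. The K\"unneth formula and Lemma \ref{both} show that $x$ is the envelope of an element of $P_1\otimes P_{w-1}$. Induction gives $\Delta x$, which is unique because $\Stab_W$ is injective. The map $\Delta$ is injective, so $P_w(v)$ is free, and the K\"unneth formula applies to all splittings of $W$.

Let $w=2$ and $y=\Delta x$. Lemma \ref{both} gives $R(u)y=y$, and hence $\rr y=0$. The transposition fixes $x$, so $x=\Stab_{2,1}(\mathrm{flip}\,y)$. Since also $x=\Stab_{2,1}(y)$, the tensor $y$ is symmetric.

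For general $w$, Lemma \ref{both} and Proposition \ref{assoc} give
\[
\Delta x\in V^{\otimes(s-1)}\otimes\Delta P_2\otimes V^{\otimes(w-s-1)}\qquad(1\leq s<w).
\]
So $\Delta x$ is symmetric and killed by each $\rr_{s,s+1}$, and hence by each $\rr_{st}$.
\end{proof}

\begin{lma}\label{stable}
The module $\Delta P_w$ is stable under $\n$.
\end{lma}

\begin{proof}
We first show that $\n\cdot\vac\subset P_1$. Up to a scalar, $\Pi_v$ is the block $\cG_{F_v}\to\cG_{F_0}$ of $\rr$ on $M(v,2)$. The support of $\cG_{F_v}$ lies in the image of the locus where the second components of $i$ and $j$ vanish. The support of $\cG_{F_0}$ lies in the image of the locus where the first components vanish. A good quotient sends the intersection of two closed invariant sets onto the intersection of their images. So the two supports meet inside $B_v$, and the image of $\Pi_v$ lies in $P_1(v)$.

By Lemma \ref{lie}, it now suffices to treat the operators $\mathsf e(\xi)$ with $\xi\in P_1$. The correspondence $\rr_{W_0,W}$ is a morphism of perverse sheaves, so by Lemma \ref{summand} it preserves $P_1\otimes P_w$. Since $V^{\otimes(w+1)}\otimes\kk_w$ is torsion free, \eqref{r additive} gives
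\begin{equation}\label{action}
\sum_{s=1}^w\rr_{0s}(\xi\otimes\Delta x)=(1\otimes\Delta)\,\rr_{W_0,W}(\xi\otimes x)\qquad(x\in P_w).
\end{equation}
Applying $\vac^*\otimes1$ shows that $\mathsf e(\xi)\Delta x\in\Delta P_w$.
\end{proof}

\subsection{Solution of the quadratic equations}

\begin{lma}\label{quadratic}
If $w\geq2v$, then $K_w(v)=U(\n)_v\cdot\vac^{\otimes w}$.
\end{lma}

\begin{proof}
We may assume $v>0$. The action of $\n$ commutes with permutations and with all $\rr_{st}$. So the right side is contained in the left side.

Let $c=\vac^*\otimes1:K_{b+1}\to K_b$, for $b\geq1$. It commutes with $\n$. It is injective on $K_{b+1}(v)$ when $b\geq v$: every multihomogeneous component then has a factor of rank zero, and by symmetry we can move that factor to the first place.

Choose a homogeneous basis $\xi_0=\vac,\xi_1,\dots$ of $V$. Write $y\in K_{b+1}(v)$ as $\sum_m\xi_m\otimes y_m$. Then $y_m\in K_b$ and $y_0=c(y)$. Applying $\vac^*\otimes1$ to the equation $\sum_s\rr_{0s}y=0$ gives $\sum_m\mathsf e(\xi_m)y_m=0$. Since $\mathsf e(\vac)=-\rv$, this reads
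\begin{equation}\label{key}
v\,c(y)=\sum_{m>0}\mathsf e(\xi_m)\,y_m.
\end{equation}
On the right, $\mathsf e(\xi_m)\in\n$ and $y_m$ has rank less than $v$. By induction on $v$ we obtain
\[
c^N\big(K_{b+N}(v)\big)\subset U(\n)_v\cdot\vac^{\otimes b}\qquad\text{for all }N\geq v,\ b\geq1.
\]
Now let $y\in K_w(v)$ and $b=w-v\geq v$. There is $z\in U(\n)_v$ with $c^v(y)=z\cdot\vac^{\otimes b}=c^v(z\cdot\vac^{\otimes w})$. Since $c^v$ is injective on $K_w(v)$, we get $y=z\cdot\vac^{\otimes w}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main prop}]
Lemmas \ref{stable}, \ref{Delta} and \ref{quadratic} give
\[
U(\n)_v\cdot\vac^{\otimes w}\subset\Delta P_w(v)\subset K_w(v)=U(\n)_v\cdot\vac^{\otimes w}.
\]
It remains to prove injectivity. Let $0\neq z\in U(\n)_v$ have Poincar\'e--Birkhoff--Witt degree $m$, so that $m\leq v\leq w$. Consider the component of $z\cdot\vac^{\otimes w}$ in which exactly the first $m$ factors have positive rank. Monomials of length less than $m$ do not contribute to it. So this component is the symmetrization of the symbol of $z$, under the embedding $\n\cong\n\cdot\vac\subset V$. It is therefore nonzero.
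\end{proof}

\section{Okounkov's conjecture for curves}\label{S6}

\subsection{Large framing}

Let $\mathbb D$ denote the dualizing complex and put $\cA_v=q_*\mathbb D_{\mathfrak H_v}[-2(g-1)v^2]$. In this section we regard all complexes as complexes of mixed Hodge modules, with every shift $[2m]$ accompanied by the Tate twist $(m)$. We approximate the stack $\mathfrak H_v$ by framed moduli spaces, as in \cite{DM}.

\begin{lma}\label{large}
For $w$ sufficiently large, $\cP_w(v)\cong\pH^0(\cA_v)$.
\end{lma}

\begin{proof}
Let $d=\dim X$, let $L=\pi^{-1}(B_v)$, and let $\iota:B_v\to X_0$ be the inclusion. By base change, $\iota^!\cG_X=\pi_*\mathbb D_L[-d]$. The zeroth perverse cohomology of this complex is the largest subobject of $\cG_X$ supported on $B_v$, namely $\cP_w(v)$.

By Proposition \ref{moduli}(4), $L$ is the stable locus in the vector bundle $\Hom(W,E_p)$ over $\mathfrak H_v$, which has rank $vw$. Let $\mathfrak Z$ be its complement and $q':\mathfrak Z\to B_v$ the projection. Since $d=2(g-1)v^2+2vw$, there is a triangle
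\[
q'_*\mathbb D_{\mathfrak Z}[-d]\longrightarrow\cA_v\longrightarrow\pi_*\mathbb D_L[-d].
\]
The stack $\mathfrak Z$ is the image of the bundle $\Hom(W,E'_p)$ over the finite type stack of Higgs bundles $E$ with a proper subpair $E'$. So $\dim\mathfrak Z\leq(v-1)w+c_0$, with $c_0$ independent of $w$. The first term of the triangle therefore lies in degrees at least $2w-2c_0$ for the standard t-structure, and hence also for the perverse one. For large $w$, the second arrow is thus an isomorphism on $\pH^0$.
\end{proof}

\subsection{The Kac polynomials}

We need the following known results. Tensor and symmetric powers of sheaves on $\bigsqcup_vB_v$ are formed with the direct sum map.

\begin{thm}\label{inputs}
The following holds.
\begin{enumerate}
\item (Kinjo--Koseki \cite[Theorem 1.2 and Section 5]{KK}.) There are pure Hodge modules $\mathcal{BPS}_v$ on $B_v$ such that
\[
\bigoplus_{v,m}\pH^m(\cA_v)[-m]\cong\Sym\Big(\bigoplus_{v>0}\mathcal{BPS}_v\otimes H^*(B\Ci^\times)\Big).
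\]
Moreover $H^*(B_v,\mathcal{BPS}_v)\cong H^{*+\dim\Hit_v}(\Hit_v)$ as graded Hodge structures.
\item (Schiffmann \cite{S1}.) With the unshifted grading,
\[
\sum_m(-1)^m\dim H^m_c(\Hit_v)\,t^m=t^{\dim\Hit_v}A_{g,v}(t,\dots,t).
\]
\item (Davison--Hennecart--Schlegel Mejia \cite{DHS1}.) The sheaf $\bigoplus_v\pH^0(\cA_v)$ is the tensor algebra on $\bigoplus_{v>0}\IC(B_v)$. The BPS Lie algebra of $(C,\mu)$ is the free Lie superalgebra on $\bigoplus_{v>0}H^*(B_v,\IC(B_v))$.
\end{enumerate}
\end{thm}

Part (3) will be used only in Section \ref{S7}.

\begin{thm}\label{thm main}
For every rank $v>0$, the $\kk$-module $\g_v$ is free, and
\[
\bar\g_v\cong H^{*+\dim\Hit_v}(\Hit_v)
\]
as graded Hodge structures. In particular $\sum_m(-1)^m\dim\bar\g_v^{\,m}\,t^{-m}=A_{g,v}(t,\dots,t)$.
\end{thm}

\begin{proof}
Freeness follows from Lemma \ref{lie}. Let $w$ be large and put $\bar\n=\n/\hbar\n$. Since $P_w(v)$ is free, its reduction modulo $\hbar$ is $H^*(B_v,\cP_w(v))$. Symmetrization and Proposition \ref{main prop} give a graded isomorphism
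\[
\Sym(\bar\n)_v\cong U(\bar\n)_v\cong H^*(B_v,\cP_w(v)).
\]
By \eqref{action}, the action of $\bar\n$ on the right side is induced by the algebraic cycles $\rr_{W_0,W}$. So this is an isomorphism of Hodge structures. Lemma \ref{large} and the degree zero part of Theorem \ref{inputs}(1) now give
\[
\Sym(\bar\n)_v\cong\Sym\Big(\bigoplus_{k>0}H^{*+\dim\Hit_k}(\Hit_k)\Big)_v.
\]
Each side is the sum of its generators of rank $v$ and of a term that depends only on the generators of smaller rank. In each degree all these Hodge structures are pure and polarizable, so they lie in a semisimple category. By induction on $v$, we may cancel the terms coming from smaller ranks. This proves the isomorphism. The formula follows from Theorem \ref{inputs}(2) and Poincar\'e duality.
\end{proof}

\section{Applications}\label{S7}

\subsection{Generators and the BPS Lie algebra}

Let $v>0$. Over the stable locus of $B_v$, the map $L\to B_v$ in the proof of Lemma \ref{large} is a $\mathbb P^{vw-1}$-bundle, and $\mathbb D_L[-d]=\Q_L[\dim B_v]$. Hence $\IC(B_v)$ occurs exactly once in $\cP_w(v)$, for every $w\geq1$.

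Let $I_v\subset V(v)$ be the equivariant cohomology of this summand for $w=1$, and put $I=\bigoplus_{v>0}I_v$. We extend functionals on $I_v$ by zero on the cohomology of the other summands. For $\xi\in I_v$ and $\eta\in\Hom_\kk(I_v,\kk)$, define
\[
e_\xi=v^{-1}\mathsf e(\xi)\in\g_v,\qquad f_\eta=\rr(\eta,\vac)\in\g_{-v}.
\]

\begin{lma}\label{chevalley}
Let $\xi\in I_{v}$ and $\eta\in\Hom_\kk(I_{v'},\kk)$. Then $e_\xi\vac=\xi$ and
\[
[f_\eta,e_\xi]=\eta(\xi)\,v\,\big(1+(2g-2)\rv\big),
\]
where $\eta(\xi)=0$ if $v\neq v'$.
\end{lma}

\begin{proof}
Consider $M(v,2)$. By Lemma \ref{summand}, $\IC(B_v)$ does not occur in $\cG_{F_k}$ for $0<k<v$. Hence, for every $v$:
\begin{quote}
$(*)$ for $0<k<v$, the blocks of $\rr$ between $V(k)\otimes V(v-k)$ and $I_v\otimes\vac\oplus\vac\otimes I_v$ vanish in both directions.
\end{quote}
For the same reason, $\Delta$ is given on the summand $\IC(B_v)$ of $\cP_2(v)$ by two scalars. They are equal and nonzero by Lemma \ref{Delta}. So $\xi\otimes\vac+\vac\otimes\xi\in K_2$, and \eqref{key} gives $e_\xi\vac=\xi$.

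Next evaluate $[e_\xi\otimes1+1\otimes e_\xi,\rr]=0$ on $\vac\otimes y$ and apply $\eta\otimes1$. This gives
\[
[f_\eta,e_\xi]=\rr(\eta\circ e_\xi,\vac)-\rr(\eta,\xi).
\]
If $v=v'$, then $\eta\circ e_\xi=\eta(\xi)\vac^*$, and the formula follows from \eqref{cartan}. If $v\neq v'$, then $\eta\circ e_\xi=0$. This holds for rank reasons when $v>v'$, and by $(*)$ when $v<v'$. Again by $(*)$, we have $\rr(\eta,\xi)\vac=0$ when $v>v'$, and $\vac^*\circ\rr(\eta,\xi)=0$ when $v<v'$. In both cases Lemma \ref{lie}(2) gives $\rr(\eta,\xi)=0$.
\end{proof}

\begin{thm}\label{thm free}
The map $\xi\mapsto e_\xi$ identifies $\n$ with the free Lie superalgebra on $I$ over $\kk$. In particular $\n/\hbar\n$ is isomorphic to the BPS Lie algebra of $(C,\mu)$.
\end{thm}

\begin{proof}
\textbf{Step 1:} We show that the tensor algebra $T(I)$ maps injectively to $V$ by acting on $\vac$. The argument computes a Shapovalov form, as in \cite{ScV}.

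Fix a homogeneous basis of $I$. Let $\xi_1,\dots,\xi_m$ be basis elements, with repetitions allowed. Let $v_1,\dots,v_m$ be their ranks and $\eta_1,\dots,\eta_m$ the dual basis elements. For a total order $s$ on $\{1,\dots,m\}$, let $e_s$ be the product of the $e_{\xi_k}$ in this order, and let $f_s$ be the product of the $f_{\eta_k}$ in the reverse order. We multiply both by the Koszul sign of $s$.

Let $H$ be the group of permutations that preserve the list $(\xi_k)$, and let $\chi:H\to\{\pm1\}$ be the Koszul sign. Then $e_{hs}=\chi(h)e_s$ already in $T(I)$. Moving the $f$'s to the right with Lemma \ref{chevalley}, we get
\[
\vac^*(f_te_s\vac)=\sum_{h\in H}\chi(h)\,\Phi(t,hs),\qquad
\Phi(t,s)=\prod_{k=1}^m v_k\Big(1+(2g-2)\sum_{l:\ k<_tl,\ k<_sl}v_l\Big).
\]
Expanding the product gives
\[
\Phi(t,s)=\sum_\psi b_\psi\,\mathbf 1_\psi(t)\,\mathbf 1_\psi(s),\qquad b_\psi>0.
\]
Here $\psi$ runs over the partially defined self-maps of $\{1,\dots,m\}$. The function $\mathbf 1_\psi(s)$ equals $1$ if $k<_s\psi(k)$ wherever $\psi$ is defined, and $0$ otherwise. Each term is a positive semidefinite matrix. If $\psi$ is the successor map of an order $s$, then $\mathbf 1_\psi$ is the indicator function of $s$. So $\Phi$ is positive definite.

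An element of $T(I)$ with the given list of letters can be written as $\sum_s\kappa(s)e_s$ with $\kappa(hs)=\chi(h)\kappa(s)$. The functional $z\mapsto\vac^*(f_tz\,\vac)$ takes the value $|H|\sum_s\Phi(t,s)\kappa(s)$ on it, and vanishes on words with any other multiset of letters. Injectivity follows.

\textbf{Step 2:} By Step 1, $T(I)_v\to U(\n)_v$ is an injective map of free graded $\kk$-modules of finite rank. By Proposition \ref{main prop}, Lemma \ref{large} and Theorem \ref{inputs}(3), the two modules have the same graded dimension. So the map is an isomorphism. The free Lie superalgebra on $I$ thus embeds in $\n$, and the two have the same enveloping algebra. By the Poincar\'e--Birkhoff--Witt theorem they are equal.
\end{proof}

\subsection{Commuting operators on parabolic Higgs moduli spaces}

\begin{cor}
The operators $\mathsf t(u)=\mathrm{str}_0\big((z^{\rv}\otimes1)R_{01}(u)\big)$, which are formal power series in $z$, commute for all values of $u$. At $z=0$, the operator $\mathsf t(u)$ acts on $V(v)$ as cup product with
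\[
\prod_{m=1}^v\frac{u-x_m}{u-x_m+\hbar},
\]
where $x_1,\dots,x_v$ are the Chern roots of $\Hom(W,E_p)$ on $M(v,1)$.
\end{cor}

\begin{proof}
The operator $R(u)$ is invertible and commutes with $z^\rv\otimes z^\rv$. So commutativity follows from \eqref{YBE} by taking the supertrace over the first two factors, which is a finite sum in each order of $z$. At $z=0$ only the block of $R(u)$ at $F_0$ contributes. By triangularity, this block is \eqref{ratio} with $k=0$.
\end{proof}

\section*{Appendix: Proof of Proposition \ref{isotropy}}

Let $\mathfrak X$ be the stack of all framed pairs with $\lambda=0$. It is open in the cotangent stack of $\mathfrak B$. A morphism $f$ from a smooth variety $S$ to $\mathfrak X$ therefore consists of a map $S\to\mathfrak B$ and a cotangent vector along it. Pulling this vector back gives a one-form $f^*\theta$ on $S$. It depends only on the isomorphism class of $f$, and it is compatible with further pullback. In a chart $[\mathsf m^{-1}(0)/(G'\times\mathrm{GL}_v)]$, it is the descent of the Liouville form of $T^*U$. In particular $d\theta$ is the symplectic form $\omega$ of $X$.

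Let $S$ be the smooth locus of a reduced irreducible component of $F'\times_{X_0}F$, and let $f_1,f_2:S\to X\subset\mathfrak X$ be the projections. Over an algebraic closure of $\Ci(S)$, lift them to points $z_1,z_2$ of $Z$. These points have the same image in the good quotient. By the Hilbert--Mumford theorem, there are cocharacters $\nu_1,\nu_2$ of $G$ such that both limits $\lim_{t\to0}\nu_k(t)z_k$ lie in the unique closed orbit of that fiber.

After replacing $S$ by a variety that is dominant and \'etale over it, we may assume that these data are defined over $S$. We obtain morphisms
\[
h_k:S\times\A^1\to\mathfrak X,\qquad (s,t)\mapsto\nu_k(t)z_k(s)\qquad(k=1,2),
\]
whose restrictions to $S\times\{0\}$ are isomorphic.

Over $t\neq0$, the morphism $h_k$ is isomorphic to $f_k\circ\mathrm{pr}_S$. So the identity $h_k^*\theta=\mathrm{pr}_S^*f_k^*\theta$ holds on a dense open subset of $S\times\A^1$, and hence everywhere. Restricting to $t=0$ gives $f_1^*\theta=f_2^*\theta$, and so $f_1^*\omega=f_2^*\omega$. Thus every component of $F'\times_{X_0}F$ is isotropic for the symplectic form $\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega$ on $F'\times F$. The bound on its dimension follows. \qed

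\end{document}
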